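\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title{The Dilations and the Tilings of Spectral Sets of Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 05B20, 05B45; Secondary 11B75, 42C15}

\keywords{Complex Hadamard matrix, spectral set, Fuglede's conjecture,
tiling, dilation}


\begin{abstract}
Newman determined the sets of integers of prime power cardinality
which tile $\Z$, and all of them are spectral. We prove the converse,
and thereby settle Fuglede's conjecture for sets of integers of prime
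power cardinality. The main step is a spectral counterpart of
Tijdeman's dilation theorem: a rational spectrum of a set of $n$
integers remains a spectrum when it is multiplied by an integer prime
to $2n$. We also show that a bounded subset of $\R$ of measure one
tiles $\R$ if it has a spectrum of prime power period. With the help
of a recent theorem of Song and Wang, both results extend from prime
powers to all numbers having at most one odd prime divisor.
\end{abstract}

\maketitle

\section{Introduction}
A complex Hadamard matrix of order $n$ is an $n\times n$ matrix $H$
whose entries have absolute value $1$ and for which $H^*H=nI$.
Let $A$ be a set of $n\geq1$ integers. A set $\Gamma$ of $n$ elements of
$\R/\Z$ is called a spectrum of $A$ if
\begin{equation}\label{eq:H}
H=\bigl(\exp(2\pi ia\gamma)\bigr)_{a\in A,\,\gamma\in\Gamma}
\end{equation}
is a complex Hadamard matrix, and $A$ is called spectral if it has a
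spectrum. We say that $A$ tiles $\Z$ with complement $C$, and write
$A\oplus C=\Z$, if every integer is uniquely of the form $a+c$ with
$a\in A$ and $c\in C$.

Fuglede \cite{Fug} conjectured that a subset $\Omega$ of $\R^d$ tiles
$\R^d$ by translations if and only if $L^2(\Omega)$ has an orthogonal
basis of exponentials. This is false for $d\geq3$ (see \cite{Tao,KM}),
and a counterexample for $d=2$ is given in \cite{Zhang}. For bounded
subsets of $\R$, the conjecture is equivalent to the assertion that a
finite set of integers is spectral if and only if it tiles $\Z$
(see \cite{DL,FS}).

The tiles are well understood when $n$ has few prime divisors.
Newman \cite{New} determined them when $n$ is a prime power, and
Coven and Meyerowitz \cite{CM} did so when $n$ has two prime divisors.
{\L}aba \cite{Laba} proved that all these tiles are spectral.
The converse is known for $n\leq5$ (see \cite{Laba,DH}), and sets of
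six points are treated in \cite{Bell}. To our knowledge, it has not
been proved for any infinite set of values of $n$, not even for the
primes.

Other results on the converse restrict the common denominator
$N$ of the spectrum, that is, they concern the group $\Z/N\Z$.
Its spectral subsets are tiles when $N$ is a prime power
\cite{Laba,FFS}. Recently, Song and Wang \cite{SW} proved this when $N$
has two prime divisors, and Tan and Zhang \cite{TZ} proved it when $N$
is square-free, extending a result of Somlai \cite{Som}.
These theorems do not settle any given cardinality, because the
denominator of a spectrum can be divisible by arbitrarily high powers
of arbitrarily many primes. For tilings, the corresponding difficulty is
removed by Tijdeman's theorem \cite{Tij}, which says that $A\oplus C=\Z$
implies $tA\oplus C=\Z$ whenever $(t,n)=1$.

The aim of this paper is to prove such a theorem for spectra, and to
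deduce Fuglede's conjecture for every prime power cardinality.
Our approach has a point in common with that of Munemasa and Tamura \cite{MT}, who
related the codes of a real Hadamard matrix to those of its transpose.
They use two properties of $H$ together. Since $H/\sqrt n$ is an
isometry, it carries information between the rows and the columns.
Since $H$ is integral, the outcome can be examined modulo an odd number
and modulo $2$. We use similar properties in studying the matrix (\ref{eq:H}) and the
partitions of $A$ into residue classes.

Section~2 contains two known lemmas. In Section~3, we show that if
$\Gamma\subset\Q/\Z$ is a spectrum of $A$ and $(t,2n)=1$, then
$t\Gamma$ is a spectrum of $A$ (Theorem~\ref{thm:dil}). Thus all the odd
primes not dividing $n$ can be removed from the denominator. For a
square-free denominator, this removal is already a consequence of
\cite{TZ}, which is the closest earlier work. The new point is that no
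condition on the denominator is needed.
In Section~4, we deal with the prime $2$ by a bound for the odd weights
of a binary code, and prove that a spectral set of prime power
cardinality tiles $\Z$ (Corollary~\ref{cor:pp}). The complement depends
only on the spectrum, so we obtain the universal tiling conjecture of
Dutkay and Jorgensen \cite{DJ} for these cardinalities. This part is
self-contained.
In Section~5, we use \cite{SW} to extend these results to all $n$ with
at most one odd prime divisor. We then show that a bounded subset of
$\R$ of measure one is a tile if it has a spectrum with such a period
$n$ (Theorem~\ref{thm:R}). This was proved in \cite{DH} for $n\leq5$.
Cardinalities with two or more odd prime divisors are not settled here
(see Remark~\ref{rem:2}).

\section{Spectra of finite sets}
Throughout, $A$ is a set of $n\geq1$ integers, and
$e(x)=\exp(2\pi ix)$. For a finite set $S\subset\Z$ and
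$\delta\in\R/\Z$, we put
\[
F(S,\delta)=\sum_{a\in S}e(a\delta).
\]
An $n$-element set $\Gamma\subset\R/\Z$ is a spectrum of $A$ exactly
when $F(A,\gamma'-\gamma)=0$ for all distinct
$\gamma,\gamma'\in\Gamma$. In particular, a translate of a spectrum is
a spectrum.

The first lemma is due to Fu and Song \cite{FS}. We include a proof so
that Section~4 will not depend on recent preprints.

\begin{lem}\label{lem:rat}
If $\Gamma$ is a spectrum of $A$ and $0\in\Gamma$, then
$\Gamma\subset\Q/\Z$.
\end{lem}
\begin{proof}
Let $z_1=1,z_2,\dots,z_n$ be the numbers $e(\gamma)$, $\gamma\in\Gamma$.
Then
\begin{equation}\label{eq:z}
\sum_{a\in A}(z_k/z_j)^a=0\qquad(j\neq k).
\end{equation}
Taking $j=1$, we see that each $z_k$ is an algebraic integer. The
equations (\ref{eq:z}) are preserved by Galois conjugation. By
Kronecker's theorem, it is therefore enough to show that any nonzero
complex numbers $z_1,\dots,z_n$ satisfying (\ref{eq:z}) have the same
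absolute value.

Let $t_1<\dots<t_m$ be the distinct values of $-\log|z_j|$, and suppose
$m\geq2$. Put $v_j=(z_j^a)_{a\in A}$. By (\ref{eq:z}), these vectors
form a basis of $\C^A$. Let $V_r$ be the span of those $v_j$ with
$-\log|z_j|=t_r$, and put $W_r=V_1+\dots+V_r$. Let
$L=\diag(a)_{a\in A}$ and $\mu=\frac1n\tr L$. For a subspace $V$ and
$t\in\R$, let $P=P_V(t)$ be the orthogonal projection onto
$\exp(tL)V$, and put
\[
g_V(t)=\tr\bigl((L-\mu I)P_V(t)\bigr).
\]
If the columns of $B_0$ form a basis of $V$ and $B=\exp(tL)B_0$, then
$P=B(B^*B)^{-1}B^*$. Hence $P'=LP+PL-2PLP$, and
\begin{equation}\label{eq:mono}
g_V'(t)=\tr\bigl((LP-PL)^*(LP-PL)\bigr)\geq0.
\end{equation}

If $v_j\in V_r$, then the entries of $\exp(t_rL)v_j$ have absolute value
$1$, so their complex conjugates are their inverses. By (\ref{eq:z}),
this vector is orthogonal to $\exp(t_rL)v_k$ for all $k\neq j$.
It follows that all the diagonal entries of $P_{V_r}(t_r)$ are equal to
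$\frac1n\dim V_r$, so that $g_{V_r}(t_r)=0$, and that
\[
g_{W_r}(t_r)=g_{W_{r-1}}(t_r)+g_{V_r}(t_r)=g_{W_{r-1}}(t_r)
\qquad(2\leq r\leq m).
\]
The diagonal entries of the projection $P_{V_1}(t_1)$ lie strictly
between $0$ and $1$. It is therefore not a diagonal matrix, and does not
commute with $L$. Thus $g_{W_1}'(t_1)>0$, and (\ref{eq:mono}) gives
\[
0=g_{W_1}(t_1)<g_{W_2}(t_2)\leq\dots\leq g_{W_m}(t_m)=\tr(L-\mu I)=0,
\]
a contradiction.
\end{proof}

Let $p$ be a prime. Every $\delta\in\Q/\Z$ can be written uniquely as
$\delta=\delta_p+\delta_{p'}$, where the order of $\delta_p$ is a power
$p^s$ of $p$ and the order of $\delta_{p'}$ is prime to $p$. Both parts
are additive in $\delta$. We call $s$ the level of $\delta$, and denote
it by $\lev\delta$. For $x\in\Z$ and $s\geq0$, we put
\[
A[x,s]=\{a\in A\mid a\equiv x\pmod{p^s}\}.
\]
The prime $p$ will always be clear from the context. Note that
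\begin{equation}\label{eq:factor}
F(A[x,s],\delta)=e(x\delta_p)F(A[x,s],\delta_{p'})
\qquad\text{if }\lev\delta\leq s.
\end{equation}
The next lemma is a standard property of vanishing sums of roots of unity.

\begin{lem}\label{lem:van}
Let $p$ be a prime. Suppose that $\delta\in\Q/\Z$ has level $s\geq1$ and
that $F(A,\delta)=0$. Then
\begin{itemize}
\item[{\rm(i)}]
$F(A[x,s],\delta_{p'})$ depends only on $x$ modulo $p^{s-1}$,
\item[{\rm(ii)}]
$F(A[x,r],\delta)=0$ for all $x\in\Z$ and $0\leq r<s$.
\end{itemize}
\end{lem}
\begin{proof}
(i) By (\ref{eq:factor}), the polynomial
\[
\sum_{x=0}^{p^s-1}F(A[x,s],\delta_{p'})T^x
\]
vanishes at the primitive $p^s$-th root of unity $e(\delta_p)$. Its
coefficients lie in the field $\Q(e(\delta_{p'}))$, over which the
cyclotomic polynomial $\Phi_{p^s}(T)=\sum_{j=0}^{p-1}T^{jp^{s-1}}$ is
irreducible. So it is the product of $\Phi_{p^s}(T)$ and a polynomial of
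degree less than $p^{s-1}$.

(ii) By (i) and (\ref{eq:factor}), we have
\[
F(A[x,s-1],\delta)
=e(x\delta_p)F(A[x,s],\delta_{p'})\sum_{j=0}^{p-1}e(jp^{s-1}\delta_p)=0.
\]
For $r<s$, the set $A[x,r]$ is a disjoint union of sets $A[y,s-1]$.
\end{proof}

\section{Dilations of spectra}
In this section, we let $\Gamma\subset\Q/\Z$ be a spectrum of $A$, and
$H$ the matrix (\ref{eq:H}). Let $p$ be a prime, and let $D(x,s)$ be the
diagonal matrix whose diagonal is the characteristic vector of
$A[x,s]\subset A$. We carry it to the column side by setting
\[
G(x,s)=H^*D(x,s)H
=\bigl(F(A[x,s],\gamma'-\gamma)\bigr)_{\gamma,\gamma'\in\Gamma}.
\]
Since $HH^*=nI$, we have, for $s\geq1$,
\begin{equation}\label{eq:G}
G(x,s)^2=G(x,s-1)G(x,s)=G(x,s)G(x,s-1)=nG(x,s).
\end{equation}

\begin{lem}\label{lem:key}
Let $p$ be a prime and $s\geq1$. For $x\in\Z$, define matrices $X(x)$
and $Y(x)$ indexed by $\Gamma$ by
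\begin{align*}
X(x)_{\gamma,\gamma'}&=
\begin{cases}F(A[x,s],\delta_{p'})&\text{if $\lev\delta<s$,}\\
0&\text{otherwise,}\end{cases}\\
Y(x)_{\gamma,\gamma'}&=
\begin{cases}F(A[x,s],\delta_{p'})&\text{if $\lev\delta=s$,}\\
0&\text{otherwise,}\end{cases}
\end{align*}
where $\delta=\gamma'-\gamma$. Then
\[
p\bigl(X(x)Y(x)+Y(x)X(x)\bigr)=2nY(x).
\]
\end{lem}
\begin{proof}
For $0\leq j<p$, put
\[
x_j=x+jp^{s-1},\qquad X_j=X(x_j),\qquad
U_j=\diag\bigl(e(x_j\gamma_p)\bigr)_{\gamma\in\Gamma}.
\]
If $\delta=\gamma'-\gamma$ has positive level, then $\gamma\neq\gamma'$,
so $F(A,\delta)=0$ and Lemma~\ref{lem:van} applies to $\delta$. By its
part (i), the matrix $Y=Y(x_j)$ does not depend on $j$.

The $(\gamma,\gamma')$-entry of $U_jG(x_j,s)U_j^*$ is
$e(-x_j\delta_p)F(A[x_j,s],\delta)$. By (\ref{eq:factor}), this is
$F(A[x_j,s],\delta_{p'})$ if $\lev\delta\leq s$. By
Lemma~\ref{lem:van} (ii), it is $0$ if $\lev\delta>s$. Thus
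\[
U_jG(x_j,s)U_j^*=X_j+Y.
\]
In the same way, the $(\gamma,\gamma')$-entry of $U_0G(x,s-1)U_0^*$ is
$F(A[x,s-1],\delta_{p'})$ if $\lev\delta<s$, and $0$ otherwise.
Since $A[x,s-1]$ is the disjoint union of the sets $A[x_j,s]$, we obtain
\[
U_0G(x,s-1)U_0^*=R,\qquad\text{where }R=\sum_{j=0}^{p-1}X_j.
\]
As the matrices $U_j$ are unitary, (\ref{eq:G}) becomes
\begin{align}
(X_j+Y)^2&=n(X_j+Y),\label{eq:sq}\\
R(X_0+Y)=(X_0+Y)R&=n(X_0+Y).\label{eq:R}
\end{align}

The condition $\lev(\gamma'-\gamma)<s$ is an equivalence relation on
$\Gamma$, and we divide all matrices into blocks according to its
classes. Then $X_j$ and $R$ are block diagonal, while the diagonal
blocks of $Y$ are zero. Let $Z$ be obtained from $Y^2$ by replacing its
diagonal blocks by zero. The off-diagonal blocks of (\ref{eq:sq}) and
(\ref{eq:R}) give
\[
X_jY+YX_j=nY-Z,\qquad RY=YR=nY.
\]
In particular, $X_jY+YX_j$ does not depend on $j$. Therefore
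\[
p(X_0Y+YX_0)=\sum_{j=0}^{p-1}(X_jY+YX_j)=RY+YR=2nY.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:dil}
Let $A$ be a set of $n$ integers, and let $\Gamma\subset\Q/\Z$ be a
spectrum of $A$.
\begin{itemize}
\item[{\rm(i)}]
Let $p$ be a prime not dividing $2n$. If $\delta$ is the difference of
two distinct elements of $\Gamma$ and $s=\lev\delta$, then
$F(A[x,s],\delta_{p'})=0$ for every $x\in\Z$.
\item[{\rm(ii)}]
If $t$ is a positive integer with $(t,2n)=1$, then $t\Gamma$ is a
spectrum of $A$.
\end{itemize}
\end{thm}
\begin{proof}
(i) For $s=0$, the assertion is just $F(A,\delta)=0$. Let $s\geq1$. The
entries of the matrices $X(x)$ and $Y(x)$ of Lemma~\ref{lem:key} lie in
the ring of integers of a cyclotomic field. Let $\mathfrak a$ be the
ideal of this ring generated by the entries of $Y(x)$. By
Lemma~\ref{lem:key},
\[
\frac{2n}{p}\,\mathfrak a\subset\mathfrak a.
\]
Now $\mathfrak a$ is a free $\Z$-module of finite rank, and the rational
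number $2n/p$ is not an integer. Hence $\mathfrak a=0$, that is, $Y(x)=0$.

(ii) By induction on the number of prime factors of $t$, we may assume
that $t$ is a prime $p$. Let $\delta$ and $s$ be as in (i). The field
$\Q(e(\delta_{p'}))$ has an automorphism sending $e(\delta_{p'})$ to
$e(p\delta_{p'})$, so (i) implies $F(A[x,s],p\delta_{p'})=0$ for every
$x$. Since $\lev(p\delta)\leq s$, it follows from (\ref{eq:factor}) that
\[
F(A,p\delta)=\sum_{x=0}^{p^s-1}e(px\delta_p)F(A[x,s],p\delta_{p'})=0.
\]
In particular $p\delta\neq0$. Thus $p\Gamma$ has $n$ elements and is a
spectrum of $A$.
\end{proof}

\begin{cor}\label{cor:red}
Let $\Gamma\subset\R/\Z$ be a spectrum of some set of $n$ integers.
Then there exist a positive integer $N$, all of whose prime divisors
divide $2n$, and a set $\Gamma'\subset\frac1N\Z/\Z$, such that every set
of integers with spectrum $\Gamma$ also has spectrum $\Gamma'$.
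\end{cor}
\begin{proof}
After a translation, we have $\Gamma\subset\frac1M\Z/\Z$ for some $M$,
by Lemma~\ref{lem:rat}. Let $t$ be the largest divisor of $M$ prime to
$2n$. By Theorem~\ref{thm:dil} (ii), we can take $N=M/t$ and
$\Gamma'=t\Gamma$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:dil} (ii) says that the entrywise $t$-th power of the
matrix (\ref{eq:H}) is again a complex Hadamard matrix. This is not true
for all complex Hadamard matrices whose entries are roots of unity.
Indeed, there is one of order $7$ whose entries are sixth roots of unity
(see \cite{Sz}), and its entrywise cube would be a real Hadamard matrix
of order $7$.
\end{rem}

\section{Sets of prime power cardinality}
If $n$ is a power of an odd prime $p$, then Corollary~\ref{cor:red}
leaves the two primes $2$ and $p$. We dispose of the former by passing
to a binary code. For $K=\Z/2\Z$, the next lemma is a lower bound for
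the odd weights in the code generated by $\prod_{s\in I}\Phi_{p^s}$, and
its role is similar to that of the bound for odd norms in
\cite[Lemma~6]{MT}. For $K=\Q$, it is the familiar counting argument for
cyclic $p$-groups (cf.\ \cite{FFS}). We write $v_p$ for the $p$-adic
valuation.

\begin{lem}\label{lem:wt}
Let $p$ be a prime, $K$ a field in which $n\neq0$, and $I$ a nonempty
finite set of positive integers. Suppose that, for each $s\in I$, the
image of $|A[x,s]|$ in $K$ depends only on $x$ modulo $p^{s-1}$.
Then $n\geq p^{|I|}$. If $n=p^{|I|}$, then
\begin{equation}\label{eq:val}
v_p(a-a')+1\in I\qquad\text{for all distinct }a,a'\in A.
\end{equation}
\end{lem}
\begin{proof}
Call the class $x+p^s\Z$ marked if $|A[x,s]|\neq0$ in $K$. The class
$\Z$ is marked. A marked class modulo $p^{s-1}$ contains at least one
marked class modulo $p^s$, and if $s\in I$, then all of its $p$
subclasses modulo $p^s$ are marked.

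Let $\ell=\max I$. Starting from $\Z$, we select marked classes modulo
$p^s$ for $s=1,\dots,\ell$. In each selected class modulo $p^{s-1}$, we
select all $p$ subclasses if $s\in I$, and one marked subclass
otherwise. This yields $p^{|I|}$ classes modulo $p^\ell$, each of which
meets $A$. Hence $n\geq p^{|I|}$. In the case of equality, $A$ consists
of one element from each of these classes. By construction, the least
$s$ for which two of these classes differ modulo $p^s$ belongs to $I$.
This gives (\ref{eq:val}).
\end{proof}

\begin{thm}\label{thm:pp}
Let $n=p^k$, where $p$ is a prime and $k\geq1$, and let
$\Gamma\subset\R/\Z$ be a spectrum of some set of $n$ integers.
Then there exist a set $I$ of $k$ positive integers and a periodic set
$C\subset\Z$, such that every set $A\subset\Z$ with spectrum $\Gamma$
satisfies {\rm(\ref{eq:val})} and $A\oplus C=\Z$.
\end{thm}
\begin{proof}
By Corollary~\ref{cor:red}, we may assume $\Gamma\subset\frac1N\Z/\Z$,
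where $N$ has no prime divisor other than $2$ and $p$. Put
\[
I=\{\lev(\gamma'-\gamma)\mid\gamma,\gamma'\in\Gamma,\;\gamma\neq\gamma'\}.
\]
Let $K=\Q$ if $p=2$, and $K=\Z/2\Z$ if $p$ is odd. In both cases,
$n\neq0$ in $K$.

Let $A$ have spectrum $\Gamma$, and let $\delta$ be the difference of two
distinct elements of $\Gamma$. If $p=2$, then $\delta_{p'}=0$. If $p$ is
odd, then the order of $\delta_{p'}$ is a power of $2$, so the minimal
polynomial of $e(\delta_{p'})$ takes an even value at $1$. In both cases,
there is a ring homomorphism $\Z[e(\delta_{p'})]\to K$ sending
$e(\delta_{p'})$ to $1$. It maps $F(S,\delta_{p'})$ to $|S|$ for every
finite $S\subset\Z$. Since $F(A,\delta)=0$ and $n\neq0$ in $K$, we cannot
have $\delta=\delta_{p'}$. Thus $0\notin I$. Applying the same
homomorphism to Lemma~\ref{lem:van} (i), we see that $A$ satisfies the
hypothesis of Lemma~\ref{lem:wt}. Hence $n\geq p^{|I|}$.

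For the opposite inequality, consider the equivalence relations
$\lev(\gamma'-\gamma)\leq s$ on $\Gamma$. For $s=0$ the classes are
singletons, since $0\notin I$. For large $s$ there is only one class.
The subgroup of $\Q/\Z$ of order $p^{s-1}$ has index $p$ in that of order
$p^s$, so a class for $s$ is the union of at most $p$ classes for $s-1$.
If $s\notin I$, it is a single such class. Hence
$n=|\Gamma|\leq p^{|I|}$. Therefore $|I|=k$, and (\ref{eq:val}) holds by
Lemma~\ref{lem:wt}.

Finally, let $\ell=\max I$ and
\[
C=\Bigl\{\sum_{1\leq s\leq\ell,\;s\notin I}c_sp^{s-1}\Bigm|
c_s\in\{0,\dots,p-1\}\Bigr\}+p^\ell\Z.
\]
For distinct $c,c'\in C$, we have $v_p(c-c')+1\notin I$. By
(\ref{eq:val}), the $p^k$ sets $a+C$ with $a\in A$ are disjoint. Each of
them consists of $p^{\ell-k}$ classes modulo $p^\ell$, so
$A\oplus C=\Z$.
\end{proof}

\begin{cor}\label{cor:pp}
Let $A$ be a set of $p^k$ integers, where $p$ is a prime and $k\geq1$.
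Then the conditions below are equivalent:
\begin{itemize}
\item[{\rm(i)}] $A$ is spectral,
\item[{\rm(ii)}] $A$ tiles $\Z$,
\item[{\rm(iii)}] $v_p(a-a')$ takes at most $k$ values as $a,a'$ range
over distinct elements of $A$.
\end{itemize}
\end{cor}
\begin{proof}
Theorem~\ref{thm:pp} gives (i)$\Rightarrow$(ii), and the equivalence of
(ii) and (iii) is Newman's theorem \cite{New}. The implication
(iii)$\Rightarrow$(i) is known \cite{Laba}, and can be seen as follows.
Let $I$ be the set of the numbers $v_p(a-a')+1$, and let $\Gamma$ consist
of the $p^{|I|}$ sums $\sum_{s\in I}c_sp^{-s}$ with $0\leq c_s<p$.
For distinct $a,a'\in A$, we have
\[
\sum_{\gamma\in\Gamma}e((a-a')\gamma)
=\prod_{s\in I}\sum_{c=0}^{p-1}e\bigl(c(a-a')p^{-s}\bigr)=0.
\]
Thus the matrix (\ref{eq:H}) has $p^k$ orthogonal rows and at most $p^k$
columns, so it is a complex Hadamard matrix.
\end{proof}

\section{Tilings of cyclic groups and of the line}
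A subset of $\Z/N\Z$ is called spectral if a set of representatives of
it in $\Z$ has a spectrum contained in $\frac1N\Z/\Z$. If $A\subset\Z$
has such a spectrum, then the elements of $A$ are distinct modulo $N$,
because the rows of (\ref{eq:H}) are distinct. We shall use the following
two results, the first of which is taken from a preprint.

\begin{itemize}
\item[(a)]
If $N$ has at most two prime divisors, then every spectral subset of
$\Z/N\Z$ tiles $\Z/N\Z$ (Song and Wang \cite{SW}; see \cite{Laba,FFS}
for prime powers).
\item[(b)]
Suppose that $A$ tiles $\Z$ and that $|A|$ has at most two prime
divisors. Let $S$ be the set of prime powers $u>1$ with $F(A,1/u)=0$, and
let $M$ be their least common multiple. Then $A\oplus(B+M\Z)=\Z$, where
\[
\sum_{b\in B}T^b=\prod_u\Phi_u(T^{M_u}).
\]
Here $u$ runs through the prime powers $u>1$ with $u\mid M$ and
$u\notin S$, and $M_u$ is the largest divisor of $M$ prime to $u$
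(\cite[Theorems B1, B2 and the proof of Theorem A]{CM}).
Moreover, $A$ is spectral \cite{Laba}.
\end{itemize}

Theorem~\ref{thm:dil} extends (a) to groups whose orders have any number
of prime divisors, with arbitrary exponents.

\begin{thm}\label{thm:ZN}
If the greatest common divisor $(2n,N)$ has at most two prime divisors,
then every spectral subset of $\Z/N\Z$ with $n$ elements tiles $\Z/N\Z$.
\end{thm}
\begin{proof}
Let $A\subset\Z$ be a set of representatives, with spectrum
$\Gamma\subset\frac1N\Z/\Z$. Let $t$ be the largest divisor of $N$ prime
to $2n$, so that $N'=N/t$ has at most two prime divisors. By
Theorem~\ref{thm:dil} (ii), $t\Gamma\subset\frac1{N'}\Z/\Z$ is a spectrum
of $A$. Hence $A$ maps injectively onto a spectral subset of $\Z/N'\Z$,
which has a tiling complement by (a). The preimage of this complement in
$\Z/N\Z$ is a tiling complement of the given set.
\end{proof}

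In particular, a spectral subset of $\Z/N\Z$ whose cardinality is prime
to $N$ is a single point, since the cardinality of a tile divides $N$.
Next, we prove the universal tiling conjecture \cite{DJ} for
cardinalities with at most one odd prime divisor. The interleaving used
in the proof is a standard construction (cf.\ \cite{DJ,DL}).

\begin{thm}\label{thm:utc}
Suppose that $n$ has at most one odd prime divisor. Then any finitely
many sets of $n$ integers having a common spectrum tile $\Z$ with a
common complement.
\end{thm}
\begin{proof}
Let the sets be $A_0,\dots,A_{m-1}$. Repeating some of them, we may
assume that $m$ is a power of $2$. By Corollary~\ref{cor:red}, they have
a common spectrum $\Gamma\subset\frac1N\Z/\Z$, where $N$ has at most one
odd prime divisor. Put
\[
\tilde A=\bigcup_{j=0}^{m-1}(j+mA_j),\qquad
\tilde\Gamma=\{\gamma\in\R/\Z\mid m\gamma\in\Gamma\}.
\]
Both sets have $mn$ elements. If $\delta$ is the difference of two
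distinct elements of $\tilde\Gamma$, then
\[
F(\tilde A,\delta)=\sum_{j=0}^{m-1}e(j\delta)F(A_j,m\delta)=0.
\]
Indeed, every term vanishes if $m\delta\neq0$, while the sum is
$n\sum_je(j\delta)=0$ if $m\delta=0$. Thus
$\tilde\Gamma\subset\frac1{mN}\Z/\Z$ is a spectrum of $\tilde A$. By (a),
the image of $\tilde A$ tiles $\Z/mN\Z$, and hence $\tilde A$ tiles $\Z$.

Since $mn$ has at most two prime divisors, we can apply (b) to
$\tilde A$. As $\tilde A$ has $n$ elements in each class modulo $m$, the
set $S$ contains every divisor $u>1$ of $m$. Hence $m\mid M$. If a prime
power $u\notin S$ is even, then $u\geq2m$ and $\Phi_u(T)=1+T^{u/2}$.
If it is odd, then $m\mid M_u$. So every factor $\Phi_u(T^{M_u})$ in (b)
is a polynomial in $T^m$, and $B+M\Z=mC$ for some $C\subset\Z$.
Restricting $\tilde A\oplus mC=\Z$ to the class of $j$ modulo $m$, we
obtain $A_j\oplus C=\Z$.
\end{proof}

\begin{cor}\label{cor:2q}
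Let $A\subset\Z$ have cardinality $2^kq^\ell$, where $q$ is a prime and
$k,\ell\geq0$. Then $A$ is spectral if and only if it tiles $\Z$.
\end{cor}
\begin{proof}
One direction is Theorem~\ref{thm:utc}, and the other is contained in (b).
\end{proof}

Let $\Omega\subset\R$ be a bounded measurable set of measure one. A set
$\Lambda\subset\R$ is called a spectrum of $\Omega$ if the functions
$y\mapsto e(\lambda y)$, $\lambda\in\Lambda$, form an orthonormal basis of
$L^2(\Omega)$. Iosevich and Kolountzakis \cite{IK} showed that every
spectrum satisfies $\Lambda+n=\Lambda$ for some positive integer $n$.
Thus the only restriction in the next theorem concerns the prime divisors
of the period. The passage to sets of integers in its proof follows
\cite{DJ}.

\begin{thm}\label{thm:R}
Let $\Omega\subset\R$ be a bounded measurable set of measure one, with a
spectrum $\Lambda$. Suppose that $\Lambda+n=\Lambda$ for a positive
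integer $n$ having at most one odd prime divisor. Then $\Omega$ tiles
$\R$ by translations.
\end{thm}
\begin{proof}
Let $\Gamma$ be the image of $\frac1n\Lambda$ in $\R/\Z$. For
$0\leq x<1/n$, put
\[
A_x=\{a\in\Z\mid x+a/n\in\Omega\}.
\]
Since $\Omega$ is bounded, only finitely many sets occur as $A_x$. Let
$\mathcal A$ be the family of those which occur for a set of $x$ of
positive measure. For $\lambda,\lambda'\in\Lambda$ and $k\in\Z$, we have
$\lambda+kn\in\Lambda$ and
\[
\int_\Omega e((\lambda+kn-\lambda')y)\,dy
=\int_0^{1/n}e(knx)\,e((\lambda-\lambda')x)\,
F\Bigl(A_x,\frac{\lambda-\lambda'}{n}\Bigr)dx.
\]
If $\lambda=\lambda'$, the left-hand side is $1$ for $k=0$ and $0$
otherwise. By the uniqueness of Fourier coefficients, $|A|=n$ for all
$A\in\mathcal A$. If $\lambda-\lambda'\notin n\Z$, the left-hand side is
$0$ for all $k$. Hence $F(A,\gamma'-\gamma)=0$ for all $A\in\mathcal A$
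and distinct $\gamma,\gamma'\in\Gamma$. In particular, $|\Gamma|\leq n$.

Suppose $|\Gamma|<n$. Take $A\in\mathcal A$ and a nonzero vector
$w\in\C^A$ orthogonal to all the vectors $(e(a\gamma))_{a\in A}$,
$\gamma\in\Gamma$. Define $f(x+a/n)=w_a$ when $A_x=A$ and $a\in A$, and
let $f=0$ elsewhere. Then $f$ is a nonzero element of $L^2(\Omega)$
orthogonal to every $e(\lambda y)$, $\lambda\in\Lambda$, which is
impossible.

Therefore $\Gamma$ is a common spectrum of the members of $\mathcal A$.
By Theorem~\ref{thm:utc}, there is a set $C\subset\Z$ with
$A_x\oplus C=\Z$ for almost all $x$. This means that the sets
$\Omega+c/n$, $c\in C$, cover almost every real number exactly once.
\end{proof}

\begin{rem}\label{rem:2}
When $n$ is a prime power, Theorem~\ref{thm:pp} can be used in place of
Theorem~\ref{thm:utc}, so Theorem~\ref{thm:R} does not depend on
\cite{SW} in that case.

Lemma~\ref{lem:key} gives no divisibility condition for $p=2$, and we do
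not know whether Theorem~\ref{thm:dil} (ii) holds for $t=2$ when $n$ is
odd. This is what prevents us from treating all cardinalities with two
prime divisors. For $n=p^kq^\ell$ with $p$ and $q$ distinct odd primes,
Theorem~\ref{thm:ZN} covers only the sets having a spectrum with odd
denominator. The smallest cardinality to which Corollary~\ref{cor:2q}
does not apply is $15$.
\end{rem}

\end{document}
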